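\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\VV}{\mathbb V}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\cT}{\mathcal T}\newcommand{\cP}{\mathcal P}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}\newcommand{\rH}{\mathrm H}\newcommand{\rU}{\mathrm U}
\newcommand{\rf}{\mathrm{rflx}}\newcommand{\ol}{\overline}
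\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\AJ}{AJ}\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Explicit level-raising classes]{Explicit level-raising classes and the Beilinson--Bloch--Kato conjecture for Rankin--Selberg motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we give a short proof of the theorems of Liu, Tian, Xiao, Zhang and Zhu on Bloch--Kato Selmer groups of Rankin--Selberg motives in ranks $0$ and $1$. Their arithmetic level-raising theorem is replaced by one cohomology class, written down from rational functions on Deligne--Lusztig varieties. The proof uses no $R=T$ theorem and no weight spectral sequence, and it removes the rigidity hypothesis on the residual representation.
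\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article, we reprove the two main theorems of \cite{LTXZZ}. They bound the Selmer group of a conjugate self-dual Rankin--Selberg product for $\GL_n\times\GL_{n+1}$ in terms of a central $L$-value or a diagonal cycle.

\subsection{Main results}

Let $F/F^+$ be a CM extension with $F^+\neq\Q$ and complex conjugation $c$. Let $F_\rf$ be generated by $F$ and the reflex fields of all its CM types, and let $F^+_\rf$ be its maximal real subfield. Fix $n\geq2$ and write $\{n,n+1\}=\{n_0,n_1\}$ with $n_i=2r_i+i$.

For $i=0,1$, let $\Pi_i$ be a \emph{relevant} representation of $\GL_{n_i}(\A_F)$: it is cuspidal and conjugate self-dual, and its archimedean components are induced from the characters $(z/|z|)^j$, $j=1-n_i,3-n_i,\dots,n_i-1$. Let $E$ be a number field containing the Hecke eigenvalues $\phi_i$ of $\Pi_i$, over whose completions the Galois representations $\rho_{\Pi_i,\lambda}$ are defined. For a prime $\lambda\mid\ell$ of $E$, let $O$ be the ring of integers of $E_\lambda$, let $T_i$ be a stable lattice in $\rho^c_{\Pi_i,\lambda}(r_i)$, and put
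\[
T=T_0\otimes T_1,\qquad V=T\otimes_OE_\lambda .
\]
Conjugation by $c$ identifies $\rH^1_f(F,V)$ with $\rH^1_f(F,\rho_{\Pi_0,\lambda}\otimes\rho_{\Pi_1,\lambda}(n))$.

A hermitian space $W$ of rank $N$ over $F$ is \emph{definite} if it is totally positive, and \emph{indefinite} if it has signature $(N-1,1)$ at one fixed real place and $(N,0)$ at the others. We write $\Sh(W,K)$ for the associated finite set, or projective Shimura variety over $F$.

\begin{definition}\label{de:suitable}
We call $\lambda$ \emph{suitable} if the following hold. The labels are those of \cite[Definition~8.1.1]{LTXZZ}.
\begin{description}
\item[(L1,2)] $\ell>4n$, and $F$, $\Pi_0$, $\Pi_1$ are unramified above $\ell$.
\item[(L3,4)] $V$, $T_0/\lambda$ and $T_1/\lambda$ are absolutely irreducible.
\item[(L5$'$)] There is $\gamma\in\Gal(\ol F/F^+_\rf)$, not in $\Gamma_F$, such that $\gamma^2$ acts nontrivially on $\mu_\ell$ and has $1$ as a simple eigenvalue on each of $T_0/\lambda$, $T_1/\lambda$, $T/\lambda$.
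\item[(L7)] For $W$ indefinite of rank $n_i$ and $K$ neat, the localization of $\rH^j(\Sh(W,K)_{\ol F},O/\lambda)$ at $\phi_i\bmod\lambda$ vanishes for $j\neq n_i-1$, whichever finite set of places is omitted from the Hecke algebra.
\end{description}
\end{definition}

\begin{theorem}\label{th:0}
If $L(\frac12,\Pi_0\times\Pi_1)\neq0$, then $\rH^1_f(F,V)=0$ for every suitable $\lambda$.
\end{theorem}

Let $S$ be a finite set of finite places of $F^+$, none above $\ell$, outside which $F/F^+$, $\Pi_0$ and $\Pi_1$ are unramified. A \emph{datum with bad set $S$} consists of definite or indefinite spaces $W_n\subset W_{n+1}=W_n\oplus Fu$ with $(u,u)=1$, and neat decomposable levels $K_n\subseteq K_{n+1}$. Outside $S$, these levels are the stabilizers of a self-dual lattice and of its sum with $\langle u\rangle$. For an indefinite datum, put $X_i=\Sh(W_{n_i},K_{n_i})$ and let $\Delta=\Sh(W_n,K_n)\to X_0\times X_1$ be the diagonal cycle.

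\begin{theorem}\label{th:1}
Let $\lambda$ be suitable. Suppose that for some indefinite datum, the Abel--Jacobi class of $\Delta$ in
\[
\rH^1\bigl(F,\rH^{2n-1}((X_0\times X_1)_{\ol F},E_\lambda(n))/(\ker\phi_0,\ker\phi_1)\bigr)
\]
is nonzero. Then $\rH^1_f(F,V)$ has dimension $1$.
\end{theorem}

\begin{remark}
Every admissible prime in the sense of \cite{LTXZZ} is suitable: we have dropped (L5-1), parts (d) and (e) of (L5-2), and the rigidity condition (L6). So the two theorems contain Theorems 1.1.5 and 1.1.9 of \cite{LTXZZ}. Theorems 1.1.1 and 1.1.7 there are special cases of the former, in which almost all primes are admissible.

The automorphic results that we quote are listed in \S\ref{ss:input}. They are inputs of \cite{LTXZZ} as well. They include the description of the cohomology of $X_i$ that is Hypothesis~3.2.10 there, for which that paper refers to work of Kisin, Shin and Zhu. We rely on it in the same way.
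\end{remark}

\subsection{Road map for the article}

The outer argument is that of Bertolini--Darmon \cite{BD}, as extended in \cite{LTXZZ}. One compares a period of eigenfunctions $f_0,f_1$ on definite groups with the ramification, at a level-raising prime $\fp$, of the diagonal cycle on the nearby indefinite groups.

In \cite{LTXZZ}, this comparison rests on a computation of the whole singular Galois cohomology of $X_0$ at $\fp$. That computation uses the weight spectral sequence, the $R=T$ theorem of \cite{Rigid}, explicit local Jacquet--Langlands correspondences, and a count of old forms by the trace formula. A semistable model of $X_0\times X_1$ and a further spectral sequence then bring in the cycle. The survey \cite{Survey} presents the same proof, and \cite{LTX,CZ} build on it.

We observe that one needs only a single Hecke eigenclass $\alpha\in\rH^{2r_0-1}(X_{0,F_\fp})$ whose residue along the special fiber is $\sum f_0(L)B_L$, where the $B_L$ are the components of the basic locus. We construct it as follows. Each $B_L$ carries determinantal sections with explicit divisors (\S\ref{ss:dl}). The level-raising congruence says exactly that a certain product of these sections has degree $0$, so it is a rational function. The divisors of these functions cancel away from the singular points of the special fiber. What remains at those points is a unit times the obstruction to the existence of $\alpha$, which therefore vanishes (\S\ref{s:class}). The first reciprocity law is then the residue formula for $\int_\Delta\alpha\cup\beta$, where $\beta$ is the cycle class attached to $f_1$ (\S\ref{s:laws}). The theorems follow in \S\ref{s:proof}.

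Several ingredients are due to others.
\begin{itemize}
\item The intersection matrix in odd rank was computed by Xiao--Zhu \cite{XZ}, and the formulae of Lemma~\ref{le:satake} are equivalent to ones in \cite[Appendix~B]{LTXZZ}. We derive both from one recursion.
\item Our model of $X_0$ is a Kudla--Rapoport divisor. Its blow-up is studied in \cite{LRZ}; we prove the little that we need.
\item Rational functions on supersingular loci were used for level raising by Zhou \cite{Zhou} and Tao \cite{Tao}, for other Shimura varieties with good reduction.
\item The second reciprocity law (\S\ref{ss:second}) is a condensed form of the argument in \cite{LTXZZ}.
\end{itemize}

Appendix~\ref{s:app} treats a separate point. If $V^c\simeq V$, then localization at primes with Frobenius $\gamma$ kills one eigenspace of $c$ on $\rH^1(F,V)$. The Chebotarev argument of \cite[\S2.6]{LTXZZ} does not seem to take this into account. It is harmless for symmetric powers of elliptic curves and large $\ell$, and the appendix deals with it in general.

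\subsection{Notations and conventions}

\begin{itemize}
\item We fix a suitable $\lambda$ and put $\Lambda=O/\lambda^m$. We may enlarge $E_\lambda$ freely. A star denotes the linear dual.
\item We carry along a character $\chi\colon\rU(1)(F^+)\backslash\rU(1)(\A^\infty_{F^+})\to1+\lambda\Lambda$, trivial on $\det K_{n_0}$. \emph{It may be taken trivial except in Appendix~\ref{s:app}.} The class $\chi\circ\det\in\rH^0(X_{0,\ol F},\Lambda)$ spans a Galois module $\Lambda(\chi)$ with $\Lambda(\chi)^c\simeq\Lambda(\chi)^*$. Put
\[
\cT_0=T_0\otimes\Lambda(\chi),\qquad\cT_1=T_1\otimes\Lambda,\qquad\cT=\cT_0\otimes\cT_1 .
\]
Thus $\cT_0^c\simeq\cT_0^*(1)$ and $\cT^c\simeq\cT^*(1)$.
\item An \emph{eigenfunction} or \emph{eigenclass} in rank $n_1$ has the eigenvalues $\phi_1$ at almost all places. In rank $n_0$, it is $\chi\circ\det$ times one with the eigenvalues $\phi_0$.
\item For a definite datum, the \emph{period} is $\cP(f_0,f_1)=\sum_{h\in\Sh(W_n,K_n)}f_0(h)f_1(h)$.
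\item A hermitian $\Z_{p^2}$-lattice $L$ is \emph{integral} if $L\subseteq L^\vee$, a \emph{vertex lattice} if moreover $pL^\vee\subseteq L$, and \emph{modular} if $pL^\vee=L$. For a vertex lattice, put $k(L)=\lfloor\frac12\dim L^\vee/L\rfloor$. A term indexed by $k(L+L')$ is zero when $L+L'$ is not integral.
\end{itemize}

\section{Preliminaries}

In this section, we state the results that we quote and fix the cohomological and geometric setup.

\subsection{Automorphic and Galois-theoretic input}\label{ss:input}

\begin{description}
\item[(A1)] \cite{CH,Car} The Galois representation of a relevant representation satisfies local-global compatibility and is pure at every finite place not above $\ell$. In particular, $\rH^j(F_w,V)=0$ for all $j$ and all $w\nmid\ell\infty$. Above $\ell$, $V$ is crystalline with weights in $[-n,n-1]$.
\item[(A2)] \cite[Theorem~1.8, Remark~4.17]{BPLZZ} If $L(\frac12,\Pi_0\times\Pi_1)\neq0$, there are a definite datum and $O$-valued eigenfunctions with $\cP(f_0,f_1)\neq0$.
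\item[(A3)] (\cite{Shin}, \cite[Theorem~1.7.1]{KMSW}, and the hypothesis recalled above.) Let $\pi^\infty$ occur in the cohomology of $\Sh(W)$, with $W$ of rank $N$. It has a base change $\Pi'$, compatible at all places of hyperspecial level, with a Galois representation $\rho'$. Suppose that $\rho'$ is irreducible and $W$ is indefinite. Then $\Pi'$ is relevant, and the multiplicity space of $\pi^\infty$ in $\rH^{N-1}$ is $\rho'^c$. If moreover $N$ is odd, then $\pi^\infty$ also occurs in the functions on $\Sh(C)$ for every definite $C$ with the same group of finite adelic points.
\item[(A4)] \cite{FL}, \cite[\S\S3--4]{BK} Let $w\mid\ell$. For a crystalline lattice $H$ with weights in $[-n,n-1]$, the image $\rH^1_f(F_w,H\otimes\Lambda)$ of $\rH^1_f(F_w,H)$ is an $\mathrm{Ext}^1$ of Fontaine--Laffaille modules. It is therefore functorial in the Galois module $H\otimes\Lambda$. The groups $\rH^1_f(F_w,H)$ and $\rH^1_f(F_w,H^*(1))$ are orthogonal. Abel--Jacobi classes on varieties with good reduction lie in $\rH^1_f$ \cite[Theorem~3.1]{Nek1}.
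\item[(A5)] \cite{Bog} The image of $\Gamma_F$ in a Hodge--Tate representation is open in its Zariski closure over $\Q_\ell$. By purity, it follows that for $z\in\Z_\ell^\times$ near $1$, some element of $\Gal(\ol F/F_\rf)$ acts on $(T_0,T_1,\Z_\ell(1))$ by the scalars $(z,1,z^2)$.
\end{description}

\subsection{Cohomology}

Take any indefinite spaces $W_n\subset W_{n+1}$ and neat levels $K_n\subseteq K_{n+1}$ that are hyperspecial above $\ell$. Let $H_i$ be the localization of $\rH^{n_i-1}(X_{i,\ol F},O(r_i))$ at $\phi_i\bmod\lambda$, and put $H=H_0\otimes H_1$. By (L7), these modules are free. By (L4), (A1) and (A3), $H$ is crystalline above $\ell$, and it is unramified of weight $-1$ at the other places of hyperspecial level.

By (L7) and the Hochschild--Serre spectral sequence, $\rH^j(F',H\otimes\Lambda)$ is the localization of $\rH^{2n-1+j}((X_0\times X_1)_{F'},\Lambda(n))$ for every field $F'\supseteq F$. The class of $\Delta$, localized at the dual maximal ideal, is an element $\AJ\in\rH^1(F,H^*(1))$. The projection formula gives
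\begin{equation}\label{eq:aj}
y\cup\AJ=\pm\int_\Delta y\ \in\rH^{j+1}(F',\Lambda(a+1))\qquad\text{for }y\in\rH^j(F',H\otimes\Lambda(a)).
\end{equation}

\begin{lemma}\label{le:typic}
Every eigenclass in $H_i\otimes\Lambda$ is a sum of elements $\theta(v)$ with $v\in\cT_i$ and $\theta\in\Hom_{\Gamma_F}(\cT_i,H_i\otimes\Lambda)$.
\end{lemma}

\begin{proof}
We may assume $\chi=1$. Let $\mathbb T$ be the reduced local Hecke algebra acting on $H_i$. By (L4) and \cite[Th\'eor\`eme~2]{Cy}, the Galois representations in $H_i\otimes\ol\Q_\ell$ are specializations of one representation over $\mathbb T$. The map $\mathbb T[\Gamma_F]\to\mathrm M_{n_i}(\mathbb T)$ is onto by Nakayama's lemma, and its kernel kills $H_i$ by (A3). So the eigenspace is a module over $\mathrm M_{n_i}(\Lambda')$, where $\Lambda'$ is a common quotient of $\mathbb T$ and $\Lambda$. Such a module is generated by images of the standard module, which is $\cT_i\otimes\Lambda'$ by \cite[Th\'eor\`eme~1]{Cy}.
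\end{proof}

\begin{definition}
A prime $\fp\notin S$ of $F^+$ above $p$ is \emph{good} if
\begin{enumerate}
\item $p$ is odd and unramified in $F$, and $\ell\nmid p(p^2-1)$;
\item $\fp$ has degree one, is inert in $F$, and splits completely in $F^+_\rf$;
\item the Frobenius $\Phi$ of $F_\fp$ has $1$ as a simple eigenvalue on each of $T_0/\lambda$, $T_1/\lambda$, $T/\lambda$, and $\cT_0^\Phi\simeq\Lambda$.
\end{enumerate}
\end{definition}

The Satake parameter of $\Pi_{1,\fp}$ always contains $1$. So for good $\fp$, the modules $T_1^\Phi$, $\cT^\Phi$, $\cT_0(-1)^\Phi$ and $\cT(-1)^\Phi$ are free summands of rank one, with $\Phi-1$ invertible on a complement. For a class $y$ in $\rH^1(F,\cT)$ or $\rH^1(F,\cT^*(1))$ that is unramified at $\fp$, we regard $\loc_\fp y$ as an element of $\Lambda$, defined up to a unit.

\subsection{Smooth models and special cycles}

Let $\fp$ be good and put $\FF=\FF_{p^2}$. Let $W$ be indefinite of rank $N$, with level at $p$ given by a self-dual lattice. Let $C$ be the definite space that differs from $W$ only at $\fp$ and at the fixed real place. We use the following standard facts; see also \cite{LZ}.

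\begin{description}
\item[(G1)] \cite{RSZ} $\Sh(W,K)$ has a smooth projective model $\cS$ over $\Z_{p^2}$. Over $\breve\Z_p$, it parameterizes polarized abelian schemes $A$ with $O_F$-action and with level structure relative to a fixed CM abelian scheme $A_0$. (Divide the model of \cite{RSZ} by the finite group permuting the $A_0$. Its reflex field lies in $F_\fp$ because $\fp$ splits in $F^+_\rf$.)

\item[(G2)] \cite[\S\S2--3]{KR} The Dieudonn\'e module of a point of $\cS(\ol\FF)$ gives a $\breve\Q_p$-space with a form $\{\,,\}$, linear in the first variable and $\sigma$-linear in the second. It also gives lattices $D^1\subset D=\{y:\{y,D^1\}\subseteq\breve\Z_p\}$ of colength one. Here $D/pD$ is a component of de Rham homology and $D^1/pD$ is the Hodge hyperplane. The double dual of a lattice is its image under the $\sigma^2$-linear operator $\tau$ with $\{x,y\}^\sigma=\{\tau y,x\}$. A homomorphism $x\colon A_0\to A$ gives a $\tau$-fixed vector of $D^1$. By Grothendieck--Messing theory, lifting the point across a square-zero thickening amounts to lifting the hyperplane, and $x$ lifts if and only if the lifted hyperplane contains it.

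\item[(G3)] \cite{RZ} The point is basic if and only if $\tau$ stabilizes a lattice. The space is then $C_\fp\otimes\breve\Q_p$, with $\tau=1\otimes\sigma^2$. The completion of $\cS$ along the basic locus is
\[
\rU(C)(F^+)\backslash\cN_N\times\rU(C)(\A_{F^+}^{\infty,\fp})/K^\fp,
\]
where $\cN_N$ is the Rapoport--Zink space. The Frobenius of $\FF$ acts by $D\mapsto\tau D$, since the Frobenius isogenies commute with homomorphisms $A_0\to A$.

\item[(G4)] \cite{KR,VW}, \cite[Theorem~B]{LZhu} For a submodule $L\subset C_\fp$, let $\cZ(L)\subseteq\cN_N$ be the locus where $L$ consists of homomorphisms, so that $\cZ(L)\cap\cZ(L')=\cZ(L+L')$. It is empty unless $L$ is integral. It is $\cN_{N-j}$ if $L$ is self-dual of rank $j$. If $L$ is a vertex lattice of rank $N$, then $B_L:=\cZ(L)$ is a smooth projective geometrically connected variety over $\FF$ of dimension $k(L)$. Its points are all the pairs $D^1\subset D$ as in (G2) lying between $L$ and $L^\vee$.

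\item[(G5)] \cite[Propositions 3.5 and 8.1]{KR} If $(x,x)$ has valuation one, then $\cZ(x)$ is a Cartier divisor. For $N=2$, it is the formal spectrum of a discrete valuation ring totally ramified of degree $p+1$ over $\breve\Z_p$.
\end{description}

We regard functions on $\Sh(C)$ as functions of a lattice in $C_\fp$, and suppress the adelic coordinate away from $\fp$. As levels are neat, all stabilizers in $\rU(C)(F^+)$ are trivial. So fiber products of the maps $B_L\to\cS$ can be computed in $\cN_N$.

\section{Computation on the basic locus}

In this section, we compute some divisors on the varieties $B_L$, deduce their intersection numbers, and evaluate the resulting Hecke operators. Put $[k]=(p^{2k}-1)/(p^2-1)$, the number of lines in $\FF^k$. Put $N_k=\prod_{i=1}^k(p^{2i-1}+1)$, the number of Lagrangians in a hermitian $\FF$-space of dimension $2k$. Define
\begin{equation}\label{eq:rec}
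t_k=(-p)^kN_k,\qquad d_0=1,\qquad d_k=t_k+(1-p^{2k})d_{k-1}.
\end{equation}
For a sequence $a=(a_k)$ and a function $f$ on modular lattices, put
\[
\Theta(a)f(L)=\sum_{L'}a_{k(L+L')}f(L').
\]

\subsection{Divisors and intersection numbers}\label{ss:dl}

Let $L\subset C_\fp$ be a vertex lattice, so that $\VV=L^\vee/L$ is hermitian of dimension $2k+1$. On $B_L$, let $U=D^1/L\subset\VV\otimes\mathcal O$ be the image of the Hodge hyperplane, and put $\cL=D/D^1=U^\perp/U$.

By (G2), the tangent bundle of the special fiber of $\cN_N$ is $\Hom(D^1/pD,\cL)$, and that of $B_L$ is $\Hom(U,\cL)$. Hence $U$ embeds $B_L$ in a Grassmannian, as the variety of $k$-dimensional subspaces with $\{U,U\}=0$. If $L$ is modular, then $L/pD\simeq\VV/U^\perp=(\sigma^*U)^*$, so the normal bundle of $B_L$ is $\sigma^*U\otimes\cL$. A rational isotropic subspace $I\subset\VV$ corresponds to a larger vertex lattice, whose variety is $B_I=\{U\supseteq I\}$.

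\begin{lemma}\label{le:div}
Let $Y\subset\VV$ be a rational maximal isotropic subspace. The determinant $s_Y$ of the pairing $\{\,,\}$ on $U\times Y$ is a section of $\det U^*$ with divisor $(p+1)\sum_{e\subseteq Y}B_e$, the sum being over rational lines.
\end{lemma}

\begin{proof}
The line $Y^\perp/Y$ is anisotropic over $\ol\FF$, so the left kernel of the pairing is $U\cap Y$. The right kernel has the same dimension, and it contains both $U\cap Y$ and $\tau^{-1}(U\cap Y)$. So $U\cap Y$ is rational, and $s_Y$ vanishes exactly on the union of the $B_e$.

Given $e$, choose a rational isotropic $I$ of dimension $k-1$ with $I^\perp\cap Y=e$. Then $B_I$ is the Fermat curve of degree $p+1$ in the projective plane of $I^\perp/I$. On it, $s_Y$ restricts to the equation $\{\,\cdot\,,e\}$ of a tangent line, which vanishes to order $p+1$ at the point $I+e$. This point lies on no other $B_{e'}$, and $B_e\cap B_I$ is reduced by (G4).
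\end{proof}

\begin{proposition}\label{pr:int}
Let $N=2r+1$. For a function $f$ on modular lattices, put $\cl(f)=\sum f(L)[B_L]\in\rH^{2r}(\cS_\FF)$. Then $\int_{B_L}\cl(f)=\Theta(d)f(L)$.
\end{proposition}

\begin{proof}
We have $B_L\cap B_{L'}=B_{L+L'}$. The bundle $U$ of $B_{L+L'}$ is a quotient of that of $B_L$, or of $B_{L'}$, by a trivial bundle. By the description of the tangent and normal bundles, the excess bundle has the class of $\sigma^*U\otimes\cL$ formed on $B_{L+L'}$. So we must show that $\int c_k(\sigma^*U\otimes\cL)=d_k$ on a variety of dimension $k$ as above. We have
\[
c_k(\sigma^*U\otimes\cL)=c_k(\sigma^*U)+c_1(\cL)\sum_{i<k}c_i(\sigma^*U)c_1(\cL)^{k-1-i}.
\]

Let $x\in\VV$ be rational and anisotropic. The section $\{\,\cdot\,,x\}$ of $U^*$ vanishes when $U\subset x^\perp$. Such a $U$ is its own left and right orthogonal in $x^\perp$, so it is a rational Lagrangian there. These zeros are reduced, as $U^\perp\cap x^\perp=U$. So the first term has degree $(-p)^kN_k=t_k$.

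Next, $c_1(U^\perp)=pc_1(U)$. By Lemma~\ref{le:div}, $c_1(\cL)=(p-1)c_1(U)=(1-p^2)\sum_{e\subseteq Y}[B_e]$. On each of these $[k]$ divisors, the sum over $i$ restricts to $c_{k-1}(\sigma^*(U/e)\otimes\cL)$. By induction, the second term has degree $(1-p^{2k})d_{k-1}$.
\end{proof}

\subsection{Hecke eigenvalues}

\begin{lemma}\label{le:satake}
Let $N=2r+\epsilon$ with $\epsilon\in\{0,1\}$. Take the Satake parameter $\{\alpha_1^{\pm1},\dots,\alpha_r^{\pm1}\}$, together with $1$ if $\epsilon=1$. Put $\mu_i=\alpha_i+\alpha_i^{-1}$ and $x_i=\mu_i-p-p^{-1}$. The Hecke eigenvalues are
\begin{align*}
\epsilon=1:\quad&\Theta(d)=p^{r^2+r}\prod_i(\mu_i-2);\\
\epsilon=0:\quad&\Theta(t)=p^{r^2}\prod_ix_i,\qquad\Theta(d-t)=-p^{r^2}(p-p^{-1})\sum_j\prod_{i\neq j}x_i.
\end{align*}
\end{lemma}

\begin{proof}
Rescale the form so that modular lattices become self-dual. The sum defining $\Theta(a)$ is then over $L'\subseteq p^{-1}L$, and the index of $a$ is $r-\mathrm{length}((L+L')/L)$. Write $L=L_0\oplus\langle e,e^*\rangle$ with a hyperbolic pair $e,e^*$. Every self-dual $L'$ is spanned by
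\[
p^je,\qquad w-(w,y)e\quad(w\in L'_0),\qquad p^{-j}(e^*+y+be),\quad\text{where }b+\bar b=-(y,y).
\]
Here $j\in\Z$ and the self-dual lattice $L'_0\subset L_0\otimes\Q$ are unique, $y$ is unique modulo $p^jL_0'$, and given $y$, the scalar $b$ is unique modulo $p^{2j}$. If $f'$ has the parameters $\alpha_1,\dots,\alpha_{r-1}$, then $L'\mapsto(p^{1-N}\alpha_r)^jf'(L'_0)$ has the parameters $\alpha_1,\dots,\alpha_r$.

We count the $L'\subseteq p^{-1}L$ with given $j$ and $L_0'$. Write $L_0=G\oplus I\oplus I^*$ and $L'_0=G\oplus p^{-1}I\oplus pI^*$, with $I,I^*$ isotropic of rank $\delta$. Put $k=r-1-\delta$, so that $G$ has rank $2k+\epsilon$.
\begin{itemize}
\item For $j=-1$ there is one lattice, of index $k$.
\item For $j=1$ we need $y\in L_0$ and $b$ integral. This gives $p^{2N-2}$ lattices, of index $k$.
\item For $j=0$ we need $y=p^{-1}y_1+y_2$, with $y_1\in G/pG$ isotropic and $y_2\in I^*/pI^*$. We also need $pb$ integral, which leaves $p$ values of $b$. If $y_1=0$, the index is $k+1$ for the integral $b$ and $k$ for the others. If $y_1\neq0$, the index is $k-1$.
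\end{itemize}
The number of nonzero isotropic $y_1$ is $\nu_k=(p^{2k}-1)(p^{2k+2\epsilon-1}+1)$. So $\Theta(a)$ in rank $N$ has the same eigenvalue as $\Theta(p^{N-1}(\mu_r+R)a)$ in rank $N-2$, where
\[
(Ra)_k=p^{-2k-1-\epsilon}\bigl(a_{k+1}+(p-1)a_k+p\nu_ka_{k-1}\bigr).
\]
By induction, this eigenvalue is $p^{r^2+\epsilon r}\bigl(\prod_i(\mu_i+R)a\bigr)_0$. Now substitute
\[
t_{k+1}=-p(p^{2k+1}+1)t_k,\qquad d_{k+1}=t_{k+1}+(1-p^{2k+2})d_k,\qquad(p^{2k}-1)d_{k-1}=t_k-d_k.
\]
For $\epsilon=1$ this gives $Rd=-2d$. For $\epsilon=0$ it gives $(R+p+p^{-1})t=0$ and $(R+p+p^{-1})d=-(p-p^{-1})t$. The lemma follows, as $t_0=d_0=1$.
\end{proof}

The geometric Frobenius acts on $T_1$ with the Satake parameter of $\Pi_{1,\fp}$ as eigenvalues, and on $T_0$ with that of $\Pi_{0,\fp}$ divided by $p$. The character $\chi$ is trivial at $\fp$. We obtain the following.

\begin{corollary}\label{co:satake}
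Let $\fp$ be good, and let $f_0,f_1$ be $\Lambda$-valued functions with the eigenvalues $\phi_0,\phi_1$ at $\fp$. Then $\Theta(d)$ acts on $f_1$ by a unit, and for some $\omega\in\Lambda^\times$,
\begin{equation}\label{eq:raise}
\Theta(t)f_0=0,\qquad\Theta(d-t)f_0=(p-1)\omega f_0 .
\end{equation}
\end{corollary}

\section{The level-raising class}\label{s:class}

In this section, we construct the class $\alpha$. Let $\fp$ be good and put $r=r_0$. Fix a totally positive $\varpi\in O_{F^+}$ that is a uniformizer at $\fp$ and a unit at the other places above $p\ell$. Let $C$ be definite of rank $2r$, with level given by a modular lattice at $\fp$ and by self-dual lattices at the other places above $p$. Let $W$ be the indefinite space that differs from $C$ only at $\fp$ and at the fixed real place.

\subsection{A regular model}

Put $W^+=W\oplus Fx$ with $(x,x)=\varpi$. At $p$, it has a self-dual lattice containing $x$, which is unique up to $\rU(W)$ by Witt's theorem. Let $X_0$ be the Shimura variety of $W$ whose level at $p$ is the stabilizer of this lattice, and whose level elsewhere is that of $C$.

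Let $\cX$ be the moduli space of points $A$ as in (G1) for $W^+$, equipped with a homomorphism $x\colon A_0\to A$ of norm $\varpi$ and with a level structure on $x^\perp$. It is finite and unramified over the smooth model for $W^+$, and its generic fiber is $X_0$. As in (G3), it is uniformized along the basic locus by $\cZ(x)\subset\cN_{2r+1}$ and the group $\rU(C)$.

In this section, $L$ and $L'$ denote modular lattices of $C_\fp$, $J$ denotes a vertex lattice with $k(J)=r-1$, and $Z$ denotes a self-dual lattice. We write $B_L$, $B_J$ and $z$ for the varieties attached to their sums with $\langle x\rangle$. They have dimensions $r$, $r-1$ and $0$.

\begin{lemma}\label{le:model}
The scheme $\cX$ is regular, and it is smooth away from the points $z$. On its blow-up $\widetilde\cX$ at these points,
\[
\mathrm{div}(p)=M+(p+1)P,
\]
where $P$ is the exceptional divisor and $M$ is smooth and transversal to $P$. The component of $P$ above $z$ is the space of lines in $(Z/pZ)^*$. In it, $Q=M\cap P$ is the hermitian hypersurface, and the tangent directions of $B_L$, for $L\subset Z$, form the Lagrangian subspace $P_{Z,L}$ that annihilates $L/pZ$.
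\end{lemma}

\begin{proof}
By (G2), $\cX$ is smooth wherever $x\notin pD$. If $x\in pD$, then $D=\breve\Z_pp^{-1}x\oplus D'$ orthogonally. As $D/D^1$ has length one, $D'$ is self-dual, hence $\tau$-stable. So the point is some $z$.

At $z$, we have $D^1/pD=(Z/pZ)\otimes\ol\FF$. So the tangent space of the ambient special fiber is $(Z/pZ)^*$, up to a line, and that of $B_L$ is the annihilator of $L/pZ$. Let $h$ be the hermitian norm on this space, a form of degree $p+1$.

Let $g\in\breve\Z_p[[y_1,\dots,y_{2r}]]$ be an equation for $\cZ(x)$ at $z$. A self-dual sublattice of $Z$ of corank one cuts out a copy of $\cN_2$ through $z$. By (G5), $g$ restricts there to a unit times an Eisenstein polynomial of degree $p+1$. So $g(0)$ has valuation one, $\cX$ is regular at $z$, and the leading form $G$ of $g\bmod p$ has degree at most $p+1$.

The form $G$ vanishes on the tangent spaces of the $B_L$, hence on all rational isotropic vectors. A nondegenerate rational plane contains $p+1$ isotropic lines, so $G$ is a constant multiple of $h$ on it. The constant $a$ does not depend on the plane: if $r\geq2$, any two anisotropic rational vectors are orthogonal to a third. Thus $G-ah$ vanishes on all rational vectors and has degree less than $p^2$. Hence $G=ah$ with $a\neq0$. In the regular local ring of $\cX$ at $z$, the element $p$ therefore has leading form proportional to $h$. As $h=0$ is smooth, the lemma follows.
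\end{proof}

Put $M^\circ=M\setminus Q$, and let $\xi$ be the hyperplane class on $P$. For $J\subseteq Z$, the orthogonal of the tangent space of $B_J$ is a linear space of codimension $r-1$. It cuts $Q$ in the $p+1$ Lagrangians containing that tangent space, each with multiplicity one. Hence
\begin{equation}\label{eq:linear}
\sum_{L\subset J}[P_{Z,L}]=\xi^{r-1}\qquad\text{on the part of $Q$ above }z.
\end{equation}

\subsection{Rational functions on the basic locus}

Let $f$ be a $\Lambda$-valued function on $\Sh(C)$ satisfying \eqref{eq:raise}. Let $\widetilde B_L\to M$ be the strict transform of $B_L$, and put $f(Z)=\sum_{L\subset Z}f(L)$. Define classes in degree $2r-2$ with coefficients $\Lambda(r-1)$ on $M$, $P$ and $Q$ by
\[
z_M=\sum_Lf(L)[\widetilde B_L],\qquad z_P=\bigl(f(Z)\xi^{r-1}\bigr)_Z,\qquad y=z_P|_Q-(p+1)z_M|_Q .
\]
Here $z_M|_Q=\sum f(L)[P_{Z,L}]$. The cohomology of these $\FF$-schemes is the absolute one.

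For $L\subset Z$ and $L\subset J$, put
\[
a(Z,L)=\sum_{L'\subset Z}(-p)^{k(L+L')}f(L'),\qquad
b(J,L)=\sum_{Z\supseteq J}a(Z,L)=\sum_{L'}(-p)^{k(L+L')}N_{k(J+L')}f(L').
\]
Also put $g_k=pt_k-(p+1)d_k$ and $g(J)=\sum_{L'}g_{k(J+L')}f(L')$.

\begin{lemma}\label{le:count}
We have
\begin{enumerate}
\item $\sum_{Z\supset L}a(Z,L)=0$ for every $L$;
\item $\sum_{L\subset J}b(J,L)=0$ for every $J$;
\item $\sum_{L\subset J\subseteq Z}\bigl(b(J,L)+g(J)\bigr)=\omega f(L)$ for every pair $L\subset Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sum in (1) is $\Theta(t)f(L)=0$. For the other parts, we compute the coefficient of $f(L')$.

For (2), we may assume that $J+L'$ lies in some $Z$. Put $k=k(J+L')$. In $Z/pZ$, the $L\subset J$ are the $p+1$ Lagrangians containing the isotropic subspace $J^\perp$. Moreover, $k(L+L')=\dim L\cap L'$ and $k=\dim J^\perp\cap L'$. Exactly one of these Lagrangians, namely $J^\perp+(J\cap L')$, meets $L'$ in dimension $k+1$. The others meet it in dimension $k$. So the coefficient is $N_k((-p)^{k+1}+p(-p)^k)=0$.

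For (3), we may assume that $L+L'$ is integral. Put $k=k(L+L')$. In $L^\vee/L$, consider $Y=Z/L$ and $I=(L+L')/L$, of dimensions $r$ and $r-k$. If $\dim Y\cap I=j$, then $\dim Y\cap I^\perp=j+k$. The $J$ are the lines of $Y$, and only those in $I^\perp$ contribute.
\begin{itemize}
\item Each of the $[j]$ lines in $I$ contributes $t_k+g_k=(p+1)(p^{2k}-1)d_{k-1}$.
\item Each of the other $p^{2j}[k]$ lines contributes $-pt_{k-1}+g_{k-1}=-(p+1)d_{k-1}$.
\end{itemize}
The total is $-(p+1)[k]d_{k-1}=(d_k-t_k)/(p-1)$, read as $0$ if $k=0$. Now (3) follows from \eqref{eq:raise}.
\end{proof}

\begin{proposition}\label{pr:zeta}
There is a canonical class $\zeta(f)\in\rH^{2r-1}(M^\circ,\Lambda(r))$ whose residue along $Q$ is $-\omega y$.
\end{proposition}

\begin{proof}
Each $Z\supset L$ gives a section $s_{Z/L}$ on $B_L$ as in Lemma~\ref{le:div}. Choose a nonzero rational section $s$ of $\det U^*$ and put
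\[
\varphi_L=\sum_{Z\supset L}(s_{Z/L}/s)\otimes a(Z,L)\ \in\FF(B_L)^\times\otimes\Lambda .
\]
This is independent of $s$ by Lemma~\ref{le:count}(1), and of the scaling of the sections since $\FF^\times\otimes\Lambda=0$. By Lemma~\ref{le:div}, its divisor is $(p+1)\sum_Jb(J,L)B_J$.

The Kummer classes of the $\varphi_L$ define a Borel--Moore class of degree $2r-1$ on a dense open subset of $M^\circ\cap\bigcup B_L$. By Lemma~\ref{le:count}(2), the divisors cancel, so the class extends to all of $M^\circ\cap\bigcup B_L$. The extension is unique because the complement has dimension less than $r$. Let $\zeta(f)$ be its image in the cohomology of $M^\circ$.

Each $B_J$ is smooth, so $\varphi_L$ has order $(p+1)\sum_{L\subset J\subseteq Z}b(J,L)$ along the exceptional divisor $P_{Z,L}$ of $\widetilde B_L$. By Lemma~\ref{le:count}(3) and \eqref{eq:linear}, the residue of $\zeta(f)$ above $z$ is
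\[
(p+1)\,\omega\sum_{L\subset Z}f(L)[P_{Z,L}]-(p+1)\sum_{J\subseteq Z}g(J)\,\xi^{r-1}.
\]
Summing Lemma~\ref{le:count}(3) over $L\subset Z$ and using (2) gives $(p+1)\sum_{J\subseteq Z}g(J)=\omega f(Z)$. So the residue is $-\omega y$.
\end{proof}

\subsection{Passage to the generic fiber}

\begin{theorem}\label{th:alpha}
Let $f$ be an eigenfunction satisfying \eqref{eq:raise}. There is an eigenclass $\alpha\in\rH^{2r-1}(X_{0,F_\fp},\Lambda(r))$ whose boundary in $\rH^{2r}_{M\cup P}(\widetilde\cX,\Lambda(r))$ is the sum of the Gysin images of $z_M$ and $z_P$.
\end{theorem}

\begin{proof}
Cup product with the Kummer class of $p$, followed by the residue along $M^\circ$, defines a specialization map $\mathrm{sp}$. It is defined on the level of complexes of sheaves on $\widetilde\cX$, and we normalize its sign so that it extends restriction to $M$. Passing to cones gives a commutative diagram with exact rows and coefficients $\Lambda(r)$:
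\[
\begin{array}{ccccccc}
\rH^{2r-1}(\widetilde\cX)&\to&\rH^{2r-1}(X_{0,F_\fp})&\to&\rH^{2r}_{M\cup P}(\widetilde\cX)&\to&\rH^{2r}(\widetilde\cX)\\
\downarrow&&\downarrow{\scriptstyle\mathrm{sp}}&&\downarrow{\scriptstyle\psi}&&\downarrow\\
\rH^{2r-1}(M)&\to&\rH^{2r-1}(M^\circ)&\to&\rH^{2r}_Q(M)&\to&\rH^{2r}(M).
\end{array}
\]
Let $\eta$ be the sum of the Gysin images of $z_M$ and $z_P$. We claim that $\psi(\eta)=y$. By absolute purity, the composites of $\psi$ with the two Gysin maps come from maps of sheaves $\Lambda_M\to\Lambda_Q$ and $\Lambda_P\to\Lambda_Q$. These can be computed on stalks, using the Kummer classes of local equations $e_M$ and $e_P$. Since $p$ is a unit times $e_Me_P^{p+1}$, the classes $\mathrm{sp}(e_M)$ and $\mathrm{sp}(e_P)$ have residues $-(p+1)$ and $1$ along $Q$. The claim follows.

The varieties $P$ and $Q$ have no geometric cohomology in odd degree, and Frobenius acts by $p^{2j}$ in degree $2j$ \cite{HM}. Since $p^2-1\in\Lambda^\times$, the groups
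\[
\rH^{2r-2}(Q,\Lambda(r)),\quad\rH^{2r-1}(Q,\Lambda(r)),\quad\rH^{2r-1}(P,\Lambda(r)),\quad\rH^{2r-3}(Q,\Lambda(r-1))
\]
all vanish. Proper base change, Mayer--Vietoris and the Gysin sequence then give three facts: the left vertical arrow is bijective; the first arrow of the bottom row is injective; and $\rH^{2r}(\widetilde\cX)$ injects into $\rH^{2r}(M)\oplus\rH^{2r}(P)$.

The image of $\eta$ in $\rH^{2r}(M)$ is that of $y$, which vanishes by Proposition~\ref{pr:zeta}. Its image in $\rH^{2r}(P)$ is, above $z$, equal to $\sum_Lf(L)[P_{Z,L}]-\xi\cdot f(Z)\xi^{r-1}=0$. So $\eta$ is a boundary. By the diagram, there is a \emph{unique} $\alpha$ with boundary $\eta$ and with $\mathrm{sp}(\alpha)=-\omega^{-1}\zeta(f)$.

The maps that change the level away from $p$ are finite \'etale, and they split over each $B_L$ and each component of $P$. So the formation of $z_M$, $z_P$ and $\zeta(f)$ commutes with pullback and trace along them. By uniqueness, $f\mapsto\alpha$ commutes with the Hecke operators away from $p$. The theorem is proved.
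\end{proof}

\section{Explicit reciprocity laws}\label{s:laws}

In this section, we relate periods to Selmer classes and to the diagonal cycle. Let $\Sel_S(\cT)\subseteq\rH^1(F,\cT)$ consist of the classes that vanish above $S$, lie in $\rH^1_f$ above $\ell$, and are unramified elsewhere.

\subsection{First explicit reciprocity law}

\begin{theorem}\label{th:first}
Take a definite datum with bad set $S$, eigenfunctions $f_0,f_1$ with values in $\Lambda$, and $s\in\Sel_S(\cT)$. Then $\cP(f_0,f_1)\cdot\loc_\fp s=0$ for almost all good $\fp$.
\end{theorem}

\begin{proof}
We exclude the $\fp$ whose residue characteristic lies below $S$, or at which some $f_i$ fails to be eigen. Multiply the forms by $\varpi$ to get spaces $C_n\subset C_{n+1}$. Now $(u,u)=\varpi$, and the levels at $\fp$ are stabilizers of modular lattices. Let $W_n\subset W_{n+1}$ be the nearby indefinite spaces.

The space of odd rank has a self-dual lattice at $p$, which gives $X_1$ and its smooth model $\cS$. The space of even rank gives $X_0$ and $\cX$ as in \S\ref{s:class}. Let $\alpha$ be the class attached to $f_0$ by Corollary~\ref{co:satake} and Theorem~\ref{th:alpha}. Let $\beta=\cl(f_1)$, which lies in $\rH^{2r_1}(\cS,\Lambda(r_1))$ by proper base change. We claim that
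\begin{equation}\label{eq:residue}
\val\int_\Delta\alpha\cup\beta=\pm\,\cP(f_0,\Theta(d)f_1),
\end{equation}
where $\val\colon\rH^1(F_\fp,\Lambda(1))\to\Lambda$ is the valuation. The left side is the degree of the boundary of $\alpha\cup\beta$ on a regular model of $\Delta$.

Suppose that $n$ is even. Take $x=u$, so that $\cX$ is a model of $\Delta$ mapping to $\cS$. As $P$ is contracted in $\cS$, the class $z_P$ contributes nothing. The degree is $\sum_Lf_0(L)\int_{B_{L\oplus\langle u\rangle}}\beta$, and \eqref{eq:residue} follows from Proposition~\ref{pr:int}.

Suppose that $n$ is odd. Choose a lattice $\Xi\subset Fu\oplus Fx$ that contains $u$ and $x$ and is self-dual at $p$. At $\fp$, it is spanned by $x$ and $(u+ax)/p$ for a unit $a$. Then $A\mapsto A\times(A_0\otimes\Xi)$ maps the model $\cS$ of $\Delta$ to $\cX$. The image lies in the smooth locus because $x$ is primitive in $\Xi$. The inverse image of $B_{L\oplus\langle x\rangle}$ is $\cZ(L+\Xi_\fp)$. This is empty unless $u\in L$. If $u\in L$, then $L=L^\flat\oplus\langle u\rangle$ and the inverse image is $B_{L^\flat}$, which is smooth of the expected dimension. So $z_M$ pulls back to $\sum f_0(L^\flat\oplus\langle u\rangle)[B_{L^\flat}]$, and \eqref{eq:residue} again follows from Proposition~\ref{pr:int}.

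By Lemma~\ref{le:typic}, $\alpha\otimes\beta$ is a sum of values of $\Gamma_F$-maps $\cT\to H\otimes\Lambda$. It is fixed by $\Phi$. Applying the polynomial in $\Phi$ that projects $\cT$ onto $\cT^\Phi=\Lambda v$, we get $\alpha\otimes\beta=\theta(v)$ for a single such map $\theta$. The local invariants of $\theta(s)\cup\AJ\in\rH^2(F,\Lambda(1))$ have sum zero. We compute them.
\begin{itemize}
\item Above $S$, the class $s$ vanishes.
\item Above $\ell$, the invariant vanishes by (A4).
\item At any other finite $w\neq\fp$, $\theta(s)$ lifts to $\rH^1_{\mathrm{ur}}(F_w,H)$. This group is finite by purity, so it pairs to zero with $\AJ$ in $O$.
\item At $\fp$, $\theta(s)$ is the cup product of $\alpha\otimes\beta$ with the unramified character $\loc_\fp s$. By \eqref{eq:aj}, \eqref{eq:residue} and Corollary~\ref{co:satake}, the invariant is a unit times $\cP(f_0,f_1)\loc_\fp s$.
\end{itemize}
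The theorem follows.
\end{proof}

\subsection{Second explicit reciprocity law}\label{ss:second}

Take an indefinite datum with bad set $S$. Take $\Gamma_F$-maps $\theta_0\colon\cT_0\to H_0\otimes\Lambda$ and $\theta_1\colon T_1\to H_1$ whose values are eigenclasses. Let $\kappa=\kappa(\theta_0,\theta_1)\in\rH^1(F,\cT^*(1))$ be the image of $\AJ$ under the transpose of $\theta_0\otimes\theta_1$.

\begin{theorem}\label{th:second}
For almost all good $\fp$, there are a definite datum with bad set $S\cup\{\fp\}$ and $\Lambda$-valued eigenfunctions such that $\cP(f_0,f_1)=\loc_\fp\kappa$ up to a unit.
\end{theorem}

\begin{proof}
Both $X_i$ have smooth models $\cS_i$. Let $C_n\subset C_{n+1}$ be the nearby definite spaces, so that $\cN_n=\cZ(u)\subset\cN_{n+1}$. Choose generators $v_0$ of $\cT_0(-1)^\Phi$ and $v_1$ of $T_1^\Phi$. By (L7), $\alpha=\theta_0(v_0)$ and $\beta=\theta_1(v_1)$ lift uniquely to eigenclasses in the absolute cohomology of the $\cS_{i,\FF}$. By \eqref{eq:aj}, $\loc_\fp\kappa$ is, up to a unit,
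\[
\int_{\Delta_\FF}\alpha\cup\beta\ \in\rH^1(\FF,\Lambda)=\Lambda .
\]

The map $\cl$ sends $O$-valued eigenfunctions on $\Sh(C_{n_1})$ to $\Phi$-fixed eigenclasses in $H_1$. It is split injective by Proposition~\ref{pr:int} and Lemma~\ref{le:satake}. By (A3), and since $T_1^\Phi$ has rank one, the rank of its target is at most that of its source. So it is bijective, and $\beta=\cl(f_1)$ for an eigenfunction $f_1$. For vertex lattices $L'\subset C_{n_0,\fp}$ with $k(L')=r_0-1$, put
\[
f_0(L')=\int_{B_{L'}}\alpha\ \in\rH^1(\FF,\Lambda)=\Lambda .
\]
This is an eigenfunction, since $\alpha$ is an eigenclass.

If $n$ is odd, then $\Delta=X_1$, and the integral is $\sum_Lf_0(L\oplus\langle u\rangle)f_1(L)$. This is a period.

If $n$ is even, then $\Delta=X_0$. For a modular $L\subset C_{n+1,\fp}$, the intersection $B_L\cap\cZ(u)$ is empty unless $u\in L^\vee$. In that case $L+\langle u\rangle=L^\flat\oplus\langle u\rangle$, and the intersection is $B_{L^\flat}$, which is smooth of the expected dimension. So the integral is $\sum_{L^\vee\ni u}f_0(L^\flat)f_1(L)$. These $L$ form one orbit under $\rU(C_{n,\fp})$ by Witt's theorem. The sum is therefore the period for the levels given by the stabilizers of one such $L$.
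\end{proof}

\section{Proof of main theorems}\label{s:proof}

In this section, we combine the two laws with the Chebotarev density theorem.

\subsection{Visible classes}

Call a class $y$ in $\rH^1(F,\cT)$ or $\rH^1(F,\cT^*(1))$ \emph{$e$-visible} if $\loc_\fp y\notin\lambda^e\Lambda$ for infinitely many good $\fp$.

\begin{proposition}\label{pr:bound}
Suppose that $m\geq2e$.
\begin{enumerate}
\item If $\cP(f_0,f_1)\notin\lambda^e\Lambda$ for a definite datum with bad set $S$, then no class in $\Sel_S(\cT)$ is $e$-visible.
\item If $\kappa$ is $e$-visible for an indefinite datum with bad set $S$, and $s_1,s_2\in\Sel_S(\cT)$, then some $a_1s_1+a_2s_2$ with $(a_1,a_2)\in O^2\setminus\lambda O^2$ is not $e$-visible.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is immediate from Theorem~\ref{th:first}. For (2), Theorem~\ref{th:second} gives a good $\fp$ and a period outside $\lambda^e\Lambda$, with bad set $S\cup\{\fp\}$. Choose $(a_1,a_2)\notin\lambda O^2$ with $\loc_\fp(a_1s_1+a_2s_2)=0$, and apply (1) to $S\cup\{\fp\}$.
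\end{proof}

Replace $\gamma$ in (L5$'$) by its prime-to-$\ell$ part. Then $\gamma^2$ fixes a summand of rank one in each of $T_0$, $T_1$ and $T$, and it acts trivially on $\Lambda(\chi)$. Let $\pr$ denote the projection onto the fixed line. Let $G\subset\Gal(\ol F/F_\rf)$ be the subgroup acting trivially on $T_0$, $T_1$, $\Z_\ell(1)$ and $\Lambda(\chi)$; it is normal in $\Gamma_{F^+}$. For a cocycle $y$ and $g\in G$, we have
\begin{equation}\label{eq:cheb}
\pr y((g\gamma)^2)=\pr y(g)+\pr y(\gamma g\gamma^{-1})+\pr y(\gamma^2).
\end{equation}
By the Chebotarev density theorem, applied to $g\gamma$, this value modulo $\lambda^m$ is $\loc_\fp y$ for infinitely many good $\fp$.

Consider the following condition.
\begin{itemize}
\item[$(*)$] Either $V^c\not\simeq V$, or some $\iota\in\Gal(\ol F/F_\rf)$ acts on $(T_0,T_1,\Z_\ell(1))$ by $(-1,1,1)$.
\end{itemize}
By Serre's open image theorem, it holds for large $\ell$ for symmetric powers of two geometrically non-isogenous elliptic curves without complex multiplication.

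\begin{lemma}\label{le:visible}
Assume $(*)$ and $\chi=1$. Let $\mathcal M$ be a finitely generated free submodule of $\rH^1(F,T)$ or $\rH^1(F,T^*(1))$. There is an $e$ such that every $y\in\mathcal M\setminus\lambda\mathcal M$ is $e$-visible for all $m\geq e$.
\end{lemma}

\begin{proof}
The two cases are symmetric, and we treat $T$. By compactness, it suffices to show that \eqref{eq:cheb} is not identically zero for each $y\neq0$. By (A5), $\Gamma_F/G$ has a central element acting on $V$ by a scalar other than $1$. So $y|_G\neq0$, and $y(G)$ spans $V$ by (L3).

If $V^c\not\simeq V$, then the pairs $(y(g),y(\gamma g\gamma^{-1}))$ span a subrepresentation of $V\oplus V^c$ that surjects onto both factors. It is everything, so \eqref{eq:cheb} is not constant. If $\iota$ exists, we may also use $\iota\gamma$ in place of $\gamma$. This changes the sign of the second term of \eqref{eq:cheb}, so one of the two functions is not constant.
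\end{proof}

\subsection{Ranks 0 and 1}\label{ss:end}

We prove the theorems under $(*)$, with $\chi=1$; Appendix~\ref{s:app} removes this condition. By (A1), every class in $\rH^1_f(F,V)$ has a nonzero multiple in $\rH^1(F,T)$ whose reductions lie in $\Sel_S(\cT)$ for all $m$.

\begin{proof}[Proof of Theorem~\ref{th:0}]
Take the nonzero period given by (A2). If $\rH^1_f(F,V)\neq0$, then Lemma~\ref{le:visible} contradicts Proposition~\ref{pr:bound}(1) for $e$ large and $m=2e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
The quotient in the statement is Poincar\'e dual to the eigenspace for $(\Pi_0^\vee,\Pi_1^\vee)$. Replacing each $\Pi_i$ by $\Pi_i^\vee=\Pi_i^c$ changes neither the conclusion nor the suitability of $\lambda$; for (L7), use Poincar\'e duality. So by (A3), we may assume that there are $\Gamma_F$-maps $\theta_i\colon T_i\to H_i$, with eigenclasses as values, such that $\kappa(\theta_0,\theta_1)\in\rH^1(F,T^*(1))$ is not torsion.

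By (A1) and (A4), $\kappa$ lies in $\rH^1_f(F,V^*(1))\simeq\rH^1_f(F,V)$, which is therefore nonzero. Suppose that this space contains two independent classes $s_1,s_2$. Then Lemma~\ref{le:visible}, applied to $O\kappa$ and to $Os_1+Os_2$, contradicts Proposition~\ref{pr:bound}(2).
\end{proof}

\appendix

\section{The self-dual case}\label{s:app}

In this appendix, we remove $(*)$. We twist by a small character $\chi$ that distinguishes $\cT$ from $\cT^c$ without shrinking the Selmer group. The limiting process is of Taylor--Wiles type, as used for Selmer groups by Sweeting \cite{Sw}. The choice of vectors is a weak form of the tame norm relation of Lai--Skinner \cite{LS}.

Put $j=1$ for Theorem~\ref{th:0} and $j=2$ for Theorem~\ref{th:1}, and suppose that $\dim\rH^1_f(F,V)\geq j$. Start from the nonzero period $\cP$, or the non-torsion class $\kappa$, of \S\ref{ss:end}. Below, \emph{bounded} means bounded independently of $m$. By (L4), neither $T/\lambda$ nor $T^*(1)/\lambda$ has $\Gamma_F$-invariants.

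\subsection{Auxiliary places}

There is $\sigma_0\in\Gal(\ol F/F(\mu_{\ell^\infty}))$ with $\det(1-\sigma_0\mid V)\neq0$. Indeed, let $\mathfrak g$ be the Lie algebra of the image of $\Gamma_F$ in $\GL(V)\times\Z_\ell^\times$. It contains $(1,2)$ by (A5). By \cite{Sen}, $\mathfrak g\otimes\mathbb C_\ell$ contains an element $(h,1)$ in which $h$ has integer eigenvalues. As $2h-1$ is invertible, the determinant does not vanish identically on the kernel of $\mathfrak g\to\Q_\ell$. Exponentiate a small element on which it is nonzero.

For each $m$, choose five places $\fq_1,\dots,\fq_5\notin S$ of $F^+$ that are prime to $\ell$, unramified in $F_\rf$ and split in $F$, with Frobenius elements very close to $\sigma_0$. Let $S_m$ be their union with $S$. The Euler factors $L(\frac12,\Pi_{0,w}\times\Pi_{1,w})^{-1}$ at $w\mid\fq_i$ have bounded valuation.

\begin{lemma}\label{le:vector}
There is a datum with bad set $S_m$, whose levels at each $\fq_i$ are pro-$q_i$ groups for the residue characteristic $q_i$, on which the period (or the class $\kappa$) of suitable integral vectors is the original one times a scalar of bounded valuation.
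\end{lemma}

\begin{proof}
We treat one place $\fq\mid q$ at a time. Multiplied by the volume of $K_{n,\fq}$, the period or the class is a $\GL_n(F^+_\fq)$-invariant form on the product of the two local representations. By multiplicity one \cite{AGRS}, it is the original value times $I/L(\frac12)$. Here $I$ is the local Rankin--Selberg integral, which takes the value $L(\frac12)$ on normalized spherical Whittaker functions.

The $\ol\Z_\ell$-span of the translates of the spherical Whittaker function of $\GL_{n+1}$ contains, on restriction to $\GL_n$, every $\ol\Z_\ell$-valued Whittaker function with compact support modulo the unipotent subgroup \cite[\S3.1]{EH}. Take the one that equals $1$ on a principal congruence subgroup $K'$ and is supported on its unipotent translates. Against the spherical function of $\GL_n$, it gives $I=\mathrm{vol}(K')$ up to a power of $q$. So for some single translate, $I/\mathrm{vol}(K')$ has valuation at most $0$. Use this translate and small pro-$q$ levels.
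\end{proof}

\subsection{Choice of the character}

The ray class group of $\rU(1)$ of conductor $\fq_i$ contains the image of the local units as a cyclic subgroup of fixed index. Its order is divisible by a power of $\ell$ as large as we please. So there is a homomorphism $\psi_i$ from this ray class group to a large cyclic $\ell$-group, in which the local units have bounded index.

Put $R=O[[X_1,\dots,X_5]]$, and let $R_m$ be its quotient by the $m$-th power of the maximal ideal. Consider the character $\prod_i(1+X_i)^{\psi_i}$ with values in $R_m^\times$, and the twist of $T\otimes R_m$ by it. Form its Selmer complex \cite{Nek2}, with no condition above $S_m$, the Fontaine--Laffaille condition above $\ell$, and the unramified condition elsewhere.

This is a perfect complex over $R_m$, compatible with base change. Its reduction has no cohomology in degrees $0$ and $3$, because there are no residual invariants. Its Euler characteristic is zero, because $V^c\simeq V^*(1)$ forces exactly half of the Hodge--Tate weights of $V$ to be negative. So it is represented in degrees $1$ and $2$ by a square matrix $A_m$ over $R_m$. The size of $A_m$ is the dimension of the residual Selmer group, which is bounded. After passing to a subsequence and reindexing, the $A_m$ are the reductions of one matrix $A$ over $R$.

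Our assumption on $\rH^1_f(F,V)$ shows that $A(0)$ has corank at least $j$. The locus where $A$ has corank at least $j$ has codimension at most $j^2\leq4$. So it contains points $\mathbf x\neq0$ arbitrarily close to $0$, over finite extensions of $E_\lambda$. Fix such a point with $\mathbf x\equiv0\bmod\lambda^a$, where $a$ is large compared with the bounds obtained so far. Enlarge $E_\lambda$, and let $\chi$ be the resulting $\Lambda$-valued character. It has the following properties.

\begin{enumerate}[label=(\alph*)]
\item The period of $(\chi\circ\det)f_0$ and $f_1$, or the class $\kappa((\chi\circ\det)\theta_0,\theta_1)$, is nonzero modulo $\lambda^a$. This follows from Lemma~\ref{le:vector}. In the second case, $\lambda^{m-a}\kappa\neq0$, since $\rH^1(F,\cT^*(1)/\lambda^a)$ injects into $\rH^1(F,\cT^*(1))$.

\item There is a free $\Lambda$-submodule of rank $j$ in $\rH^1(F,\cT)$, a bounded multiple of which lies in $\Sel_{S_m}(\cT)$. Indeed, take it inside the kernel of $A(\mathbf x)$. For $w$ above $S_m$, the groups $\rH^0(F_w,\cT)$ and $\rH^0(F_w,\cT^*(1))$ have bounded order, because this holds without the twist and $\chi\equiv1\bmod\lambda^a$. By local duality and the Euler characteristic formula, so does $\rH^1(F_w,\cT)$.

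\item Some element $\iota$ of an inertia group above some $\fq_i$ acts on $\cT$ by a scalar $b$, with $b-1$ and $b-b^{-1}$ of bounded valuation. This holds because $\mathbf x\neq0$.
\end{enumerate}

\subsection{End of the proof}

Let $y$ be a class in $\rH^1(F,\cT)$ with $\lambda^{m-e_0}y\neq0$ for a bounded $e_0$. We show that $y$ is $e$-visible for a bounded $e$. The same argument applies to $\cT^*(1)$.

The element $\iota$ of (c) is central in $\Gamma_F/G$, so $b-1$ kills the kernel of restriction to $G$. By (L3), the image of $O[\Gamma_F]$ in $\mathrm{End}(\cT)$ has bounded index. Hence the $O$-span of $y(G)$ has bounded index in $\cT$, and $\pr y(g)$ has bounded valuation for some $g\in G$.

Evaluate \eqref{eq:cheb} at $1$, $g$ and $\iota g\iota^{-1}$. The element $\gamma\iota\gamma^{-1}$ acts by $b^{-1}$. So the ideal generated by the three values contains
\[
\pr y(g)+\pr y(\gamma g\gamma^{-1})\qquad\text{and}\qquad b\pr y(g)+b^{-1}\pr y(\gamma g\gamma^{-1}).
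\]
It therefore contains $(b-b^{-1})\pr y(g)$, and one of the three values has bounded valuation. This proves the visibility of $y$.

By (a) and (b), Proposition~\ref{pr:bound} now gives a contradiction for large $m$. Theorems \ref{th:0} and \ref{th:1} are proved.

\end{document}
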